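\documentclass[oneside]{amsart}
\usepackage{amssymb}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\K}{\mathsf K}
\newcommand{\CP}{\mathbb P^2}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\Fr}{\operatorname{Fr}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\begin{document}

\title{On the Poincar\'e Problem for Foliations without Rational First Integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
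Let $\F$ be a holomorphic foliation on $\CP$ with no rational first integral. We bound the degree of its irreducible invariant curves by a computable function of the degree of $\F$ and of the exponents of its singularities. The singularities are arbitrary, and the genus of the curve does not enter. It follows that all the invariant algebraic curves of such a foliation can be computed. When there is no Liouvillian first integral, the bound is linear in each of the two parameters.
\end{abstract}

\maketitle

\section{Introduction}

In 1891 Poincar\'e \cite{Po} tried to bound the degree of the algebraic solutions of a polynomial differential equation in two variables by means of the exponents of its singular points. Bounding the degree of the irreducible curves invariant by a foliation $\F$ of $\CP$ has since been called the Poincar\'e problem. Such a bound is the missing step in the integration procedure of Prelle and Singer \cite{PrS}, and algorithms like those of \cite{CC} take one as input.

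Cerveau and Lins Neto \cite{CL} found a bound for nodal curves, and Carnicer \cite{Ca} found one in the absence of dicritical singularities. When dicritical singularities are present, the known bounds use further information. Campillo and Carnicer \cite{CaC} use the singularities of the curve. Galindo and Monserrat \cite{GM} treat first integrals when there is a single dicritical divisor. Pereira \cite{Pe} bounded the degree, for foliations of general type, in terms of the plurigenera and of the genus of the curve. For generic leaves of algebraically integrable foliations the plurigenera were later removed \cite{PS,SS,Va}, but the genus remained. For foliations with a Liouvillian but no rational first integral, Cousin, Lins Neto and Pereira \cite{CLP} produce one invariant curve of bounded degree.

Lins Neto \cite{LN} showed that exponents alone cannot give a bound in general. He exhibited families with constant degree and constant local type containing invariant curves of arbitrarily large degree. Those curves are level sets of rational first integrals. Our main result says that this is the only obstruction. We measure the exponents by an integer $\Lambda(\F)$, defined in Section \ref{exponents}, which depends only on the formal types of the singularities of $\F$.

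\begin{theorem}\label{main}
There is a computable function $B$ with the following property. If a foliation $\F$ of degree $d$ on $\CP$ has no rational first integral, then every irreducible algebraic curve invariant by $\F$ has degree at most $B(d,\Lambda(\F))$.
\end{theorem}

Outside the class of equations solvable by quadratures the bound takes a simple form.

\begin{theorem}\label{linear}
There is an absolute constant $c$ such that, if a foliation $\F$ of degree $d$ on $\CP$ has no Liouvillian first integral, then every irreducible invariant curve $C$ satisfies
\[
\deg C\le c\cdot\Lambda(\F)\cdot d .
\]
\end{theorem}

For a foliation defined over $\overline\Q$, the reduction of singularities computes an upper bound for $\Lambda(\F)$, and the invariant curves of a given degree are found by elimination. We obtain the following.

\begin{corollary}
There is an algorithm which, given a foliation on $\CP$ defined over $\overline\Q$ and without rational first integral, lists all its invariant algebraic curves.
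\end{corollary}

The proof follows the pattern of Siegel's method in transcendence theory. We construct an auxiliary polynomial, in a local first integral and its derivatives, which vanishes to a fixed order along $C$. If $C$ meets a line in many points, the polynomial must vanish to high order along the leaves through that line. A zero estimate shows that this is impossible. The construction rests on two observations. First, the number of differential monomials of weight at most $J$ grows subexponentially, so a bounded increase of the weight costs almost nothing. Second, after a Frobenius pull-back the genus of $C$ disappears from the count of sections.

Several tools are borrowed. The surface swept out by the leaves through a curve comes from Bogomolov--McQuillan \cite{BM} and Bost \cite{Bo}. Counting sections of Frobenius pull-backs goes back to Gieseker \cite{Gi}. The zero estimate combines the differentiation argument of Ein and Lazarsfeld \cite{EL} with that of the Grauert--M\"ulich theorem. Lemma \ref{order} is a form of results of Singer \cite{Si} and Casale \cite{Cs}.

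We close with examples showing that neither the exponents nor the hypothesis on first integrals can be dropped from Theorem \ref{main}.

\section{The exponents and the order of a foliation}\label{exponents}

From here until the last section, $\F$ is a foliation of degree $d$ on $\CP$ without rational first integral. Thus $d\ge1$, and by Jouanolou's theorem \cite{Jo} there are at most $d(d+1)/2+2$ irreducible invariant curves. Our reference for the index formulas is \cite{Br}.

Let $\G$, on the surface $S$, be the \emph{safe resolution} of $\F$ in the sense of \cite{Pe}: we reduce the singularities and then blow up every singular point once more. The irreducible $\G$-invariant curves are smooth, and they meet transversely at singular points of $\G$. Each singular point $q$ has a Milnor number $\mu_q$ and two formal separatrices $\Sigma_q,\Sigma'_q$, each with its Camacho--Sad index.

\begin{definition}
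We denote by $\Lambda=\Lambda(\F)$ the least integer such that
\[
\Lambda\ \ge\ 1+\sum_{q}\bigl(\mu_q+|\CS(\G,\Sigma_q,q)|+|\CS(\G,\Sigma'_q,q)|\bigr).
\]
\end{definition}

Let $H$ be the pull-back of a line and $N$ the normal bundle of $\G$. For a curve $C$ on $S$ we put $\deg C=C\cdot H$. If $C$ is irreducible and invariant, let $Z_q\le\mu_q$ be the vanishing order at $q$ of a local generator of $T\G$ restricted to $C$. Then $C^2=\sum\CS(\G,C,q)$ and $N\cdot C=C^2+\sum Z_q$. The Baum--Bott index at $q$ is $2\mu_q$ plus the two Camacho--Sad indices. Hence
\begin{equation}\label{numbers}
|C^2|\le\Lambda,\quad |N\cdot C|\le\Lambda,\quad |N^2|\le2\Lambda,\quad N\cdot H=d+2,\quad K_\G\cdot H=d-1 .
\end{equation}

\subsection*{Differential invariants}
Put $\K=\C(x,y)$, and choose the coordinates so that $\F$ is generated by $v=\partial_x+f\partial_y$ with $f\in\K$. The derivatives $u_i=\partial_y^iu$ of a local first integral $u$ satisfy
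\[
v(u_i)=-\sum_{j=1}^i\binom ij(\partial_y^jf)\,u_{i-j+1}.
\]
Regarding the $u_i$ as indeterminates, this formula extends $v$ to $\K_r=\K(u_1,\dots,u_r)$. This is the function field of the variety of $r$-jets of first integrals, taken modulo constants. The group $G_r$ of $r$-jets of automorphisms of $(\C,0)$ acts by $u\mapsto g\circ u$ and commutes with $v$. Let $L_r\subset\K_r$ be the kernel of $v$. By hypothesis $L_0=\C$.

\begin{definition}
The \emph{order} of $\F$ is the least $r$ with $L_r\ne\C$, or $\infty$ if there is no such $r$.
\end{definition}

\begin{lemma}\label{order}
If the order $r$ is finite, then $r\le3$ and $L_r=\C(\Phi)$, where for $r=1,2,3$ respectively
\[
\Phi=\psi u_1^\eta,\qquad
\Phi=\frac1{u_1}\Bigl(\frac{u_2}{u_1}+\psi\Bigr),\qquad
\Phi=\frac1{u_1^2}\Bigl(\frac{u_3}{u_1}-\frac32\frac{u_2^2}{u_1^2}+\psi\Bigr),
\]
with $\psi\in\K$ and $\eta$ a positive integer.
\end{lemma}

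\begin{proof}
The fields $L_r$ and $\K_{r-1}$ are linearly disjoint over $L_{r-1}=\C$. So $L_r$ has transcendence degree one, and $L_r=\C(\Phi)$ by L\"uroth's theorem. The group $G_r$ is connected and solvable. We may therefore assume that it acts on $\Phi$ by affine maps and that $\Phi$ is an eigenvector of the homotheties. This settles the case $r=1$.

For $r\ge2$, the subgroup $u\mapsto u+cu^r$ has fixed field $\K_{r-1}$, so it acts on $\Phi$ by nontrivial translations. If $r\ge4$, this subgroup lies in the commutator of the unipotent radical, because $[u^2\partial_u,u^{r-1}\partial_u]=(r-3)u^r\partial_u$. It would then act trivially. Hence $r\le3$.

If $r=3$, the maps $u\mapsto u/(1+cu)$ fix $\Phi$, since the homotheties act on them and on $u\mapsto u+cu^3$ with different weights. Thus for $r=2,3$ a multiple of $\Phi$ differs from the stated expression with $\psi=0$ by an invariant of the unipotent radical. Such an invariant lies in $\K(u_1)$, and homogeneity determines its form.
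\end{proof}

Suppose that the order is $1$ or $2$, and put $\omega=dy-f\,dx$. The local first integrals $Y$ with $\Phi(Y)=1$, respectively $\Phi(Y)=0$, satisfy
\[
dY=\Omega=e^{-\int\beta}\omega,
\]
where $\beta$ is a closed rational $1$-form with $d\omega=\beta\wedge\omega$. In particular $\F$ has a Liouvillian first integral. The \emph{residue} of a curve $C\subset S$ is $\rho(C)=\Res_C\beta-\ord_C\omega$. It vanishes unless $C$ is invariant, and the residue theorem gives the numerical equivalence
\begin{equation}\label{residues}
\sum_C\rho(C)\,C\equiv N .
\end{equation}

\subsection*{Bundles of differential polynomials}
Give $u_i$ the weight $i$, and fix $J\ge r\ge0$. On the regular locus of $\G$, consider the functions on $r$-jets of first integrals which, in a foliated chart, are polynomials of weight at most $J$ in the transverse derivatives $u_1,\dots,u_r$. They form an algebraic vector bundle. Its rank $w$ is the number of monomials of weight at most $J$ in $u_1,\dots,u_r$.

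Let $\W=\W_{r,J}$ be the reflexive, hence locally free, extension of this bundle to $S$. A section $P$ of $\W$ can be evaluated on a local first integral $u$, giving a function $P(u)$. The group $G_r$ acts on $\W$, and so do the local sections of $T\G$.

\begin{lemma}\label{filtration}
The bundle $\W$ has a $T\G$-stable filtration with $w$ graded pieces. Each piece is a subsheaf of some $N^{m}$, $0\le m\le J$, endowed with the Bott connection. It is equal to $N^m$ at regular points and has colength at most $J^2\mu_q$ at a singular point $q$.
\end{lemma}

\begin{proof}
Order the monomials by weight. Modulo terms of smaller weight, a monomial of weight $m$ transforms as a section of $N^m$. This gives the filtration on the regular locus, and we extend it by saturation.

Let $\mathcal I$ be the ideal of the singular scheme, so that $TS\to N$ has image $\mathcal IN$. If $Q_1,Q_2,\dots$ are products of $m_1,m_2,\dots$ local vector fields, with $m_i\le r$ and $m=\sum m_i\le J$, then $\prod Q_i(u)$ is a section of $\W$. Hence the piece attached to $\prod u_{m_i}$ contains $\mathcal I^mN^m$. The colength of this sheaf at $q$ is $\binom{m+1}2\mu_q$.
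\end{proof}

The generic fiber $\W_\K$ is a subspace of $\K_r$. We shall need the condition
\begin{equation}\tag{$*$}
\text{the multiplication map }\W_\K\otimes_\C L_r\to\K_r\text{ is injective.}
\end{equation}
It holds when $r$ is smaller than the order. It also holds when $r=1$, the order is $1$ and $\eta>J$, since $1,u_1,\dots,u_1^J$ are then linearly independent over $\K(\Phi)$.

\section{Expansions along an invariant curve}

Let $C\subset S$ be an irreducible invariant curve. Choose $s,z\in\K$ with $\ord_Cs=1$ and $z$ nonconstant on $C$. The completed local ring of $S$ along $C$ is then $\C(C)[[s]]$. Near a general point of $C$, a first integral with $du\neq0$ has an expansion
\[
u=\alpha_0+\sum_{i\ge1}\alpha_i(z)s^i,\qquad\alpha_0\in\C .
\]
Give $\alpha_i$ the weight $i$. Let $e_C(J)$ be the dimension over $\C(C)$ of the span of the monomials of weight at most $J$ in $\alpha_1,\alpha_2,\dots$. It does not depend on $u$. Clearly $e_C(J)\le M(J)$, where $M(J)$ is the number of partitions of integers at most $J$.

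\begin{lemma}\label{rank}
\begin{enumerate}
\item If $\F$ has order $3$, then $e_C(J)\le(J+1)^2$.
\item If $\F$ has order $2$, then $e_C(J)\le2J+1$ unless $\rho(C)\in\{2,\dots,J+1\}$.
\item If $\F$ has order $1$ and $\rho(C)<1$, then $e_C(J)\le\min\{J+1,\ \eta(1-\rho(C))\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $\alpha_0=0$. The equation $v(u)=0$ is a triangular linear system for the $\alpha_i$, and the powers of $u$ provide a fundamental system of solutions. So the $\alpha_i$ generate a union of Picard--Vessiot extensions of $\C(C)$. Its Galois group $G_C$ is a proalgebraic group of formal diffeomorphisms, acting by $u\mapsto g\circ u$.

Elements of this extension are linearly independent over $\C(C)$ exactly when their orbit maps are linearly independent. Hence $e_C(J)$ is at most the dimension of the space of functions on $G_C$ spanned by the monomials of weight at most $J$ in the Taylor coefficients of $g$. After a change of $u$ we have $G_C=D\ltimes U$, where $D\subset\C^*$ acts linearly and $U$ is tangent to the identity.

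The series $\Phi(u)$ is killed by $v$, so $\Phi(u)=\phi(u)$ for some $\phi\in\C((u))$. Every $g\in G_C$ preserves this identity. In order $1$ this means that $g$ preserves $du^\eta/\phi=\Omega^\eta$. If $\rho=\rho(C)<1$, this differential is formally equivalent to $u^{-\eta\rho}du^\eta$. Its stabilizer is cyclic of order $\eta(1-\rho)$, which proves (3).

In orders $3$ and $2$, a vector field $\xi\partial_u$ in the Lie algebra of $U$ satisfies, respectively,
\[
\xi'''=2\phi\xi'+\phi'\xi,\qquad\qquad \xi'-\phi\xi=\text{constant}.
\]
So this Lie algebra has finite dimension. Two vector fields vanishing to distinct orders $\ge2$ generate an infinite dimensional algebra, hence $\dim U\le1$.

If $U$ is trivial, then $e_C(J)\le J+1$. Otherwise $U=\exp(\C\,\xi\partial_u)$ with $\ord\xi=\kappa+1\ge2$. The $i$-th coefficient of $\lambda\exp(\tau\xi\partial_u)$ is $\lambda$ times a polynomial in $\tau$ of degree at most $(i-1)/\kappa$. Therefore
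\[
e_C(J)\le\min\{|D|,J+1\}\cdot(\lfloor J/\kappa\rfloor+1),
\]
which proves (1).

For (2) we may assume $\kappa\le J$. If the constant $\xi'-\phi\xi$ is zero, then $\Omega$ is a multiple of $du/\xi$ and $\rho(C)=\kappa+1$. If it is not zero, then $D$ fixes $\xi\partial_u$, since it preserves both this constant and the line $\C\,\xi\partial_u$. In that case $|D|\le\kappa$ and $e_C(J)\le2J$.
\end{proof}

Now fix positive integers $a$ and $k$, and put
\[
\E=\W\otimes\OO_S(aC),\qquad\E[t]=\E\otimes_\C\C[t].
\]
Let $u$ be a first integral with $du\ne0$, defined near a point of $C$ where $\G$ is regular. For a section $P$ of $\E[t]$, let $P(u)$ be the meromorphic function obtained by evaluating on $u$ and setting $t=u$. Let $\E^j_u\subset\E[t]$ be the subsheaf defined, at the generic point of $C$, by the condition
\[
\ord_CP(u)\ge j-a .
\]

\begin{lemma}\label{levels}
The sheaf $\E[t]/\E_u^k$ has a filtration with at most $k\,e_C(J+k)$ graded pieces. Each of them is a line bundle on $C$ of degree at most $c_0\Lambda$, where $c_0=J+a+k+2k^2w(J^2+1)$.
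\end{lemma}

\begin{proof}
For $j<k$, the sheaf $\mathcal L_j=\E_u^j/\E_u^{j+1}$ is a torsion free $\OO_C$-module. Taking the coefficient of $s^j$ in $s^aP(u)$ embeds its generic fiber in the span of the monomials of weight at most $J+j$ in the $\alpha_i$. Hence its rank is at most $e_C(J+k)$.

Let $T\G$ act on $\E[t]$, killing $t$. It preserves each $\E_u^j$. So $\mathcal L_j$ is a stable subquotient of
\[
\mathcal B=\E|_{kC}\otimes\C[t]/(t-\alpha_0)^k .
\]
By Lemma \ref{filtration}, $\mathcal B$ has a stable filtration with at most $2k^2w$ steps. Each step is of one of two kinds:
\begin{itemize}
\item a subsheaf of a line bundle $\mathcal N=N^m(iC)|_C$, with $0\le m\le J$ and $|i|\le a+k$;
\item a sheaf supported at the singular points, of length at most $J^2\mu_q$ at $q$.
\end{itemize}
Saturating the induced filtration of $\mathcal L_j$ gives a stable filtration by line bundles. Let $\mathcal Q$ be one of them. It carries a meromorphic connection with poles only at singular points of $\G$, and $\deg\mathcal Q=-\sum_q\Res_q\mathcal Q$.

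Fix $q$, with local coordinate $z$ on $C$. A generator of $T\G$ restricts to a unit times $z^{Z_q}\partial_z$. So the residue of a connection on a line bundle is determined by the action of this generator modulo $z^{Z_q}$.

The filtration of $\mathcal B$ induces one on the stalk $\mathcal Q_q$. Take the highest step which comes from a line bundle $\mathcal N$ and has length at least $Z_q$. It exists because the last nonzero step has infinite length. This step is a quotient of $z^{l}\mathcal Q_q$ with $l\le2k^2w(J^2+1)\mu_q$. It is also a quotient of $z^{l'}\mathcal N_q$ with $l'\ge0$. Therefore
\[
\Res_q\mathcal Q+l=\Res_q\mathcal N+l' .
\]
Since $\Res_q\mathcal N=-(m+i)\CS(\G,C,q)-mZ_q$, taking real parts and summing over $q$ gives $\deg\mathcal Q\le c_0\Lambda$.
\end{proof}

\section{A zero estimate}

We keep $C$ and $\E$ as above, and write $\delta=\deg C$. Fix an integer $c$ with
\begin{equation}\label{constants}
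c\ge(a+J+1)\Lambda,\qquad\delta\ge c,\qquad\delta\ge J(d+2),
\end{equation}
and put $\varepsilon=c/\delta\le1$.

Only finitely many coherent sheaves and maps will occur in the proof of Proposition \ref{key}. We spread them out over a finitely generated ring, in such a way that exact sequences stay exact on the fibers. We then reduce at a closed point, in a small enough open subset, of large characteristic $p$. With $\Fr$ the Frobenius morphism, put
\[
h_p(\mathcal A)=h^0\bigl(S_p,\ \Fr^*\mathcal A_p\otimes\OO(\lfloor\varepsilon p\rfloor H)\bigr).
\]
As $\Fr$ is flat, $h_p$ is monotone under inclusions and subadditive in exact sequences.

\begin{lemma}\label{count}
\begin{enumerate}
\item If $\mathcal Q$ is a line bundle on $C$ of degree at most $c-\Lambda$, then $h_p(\mathcal Q)\le2cp^2+p$.
\item If $\mathcal Q$ is a line bundle of degree at most $-2$ on a general line $T$, then $h_p(\mathcal Q)=0$.
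\item $h_p(\E)\ge p^2w\bigl(ac-2(a+J)^2\Lambda\bigr)+O(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a line bundle $\mathcal Q$ on a smooth curve $\Gamma\subset S$, the sheaf $\Fr^*\mathcal Q$ is a line bundle on $p\Gamma$. It is filtered by the sheaves $\mathcal Q^p(-j\Gamma)$ on $\Gamma$, with $0\le j<p$. After twisting, these have degree at most $2cp$ in case (1) and negative degree in case (2). This proves both items.

For (3) we use Lemma \ref{filtration}. The twisted pull-backs of the graded pieces of $\E$ have no $H^2$, because their $H$-degrees are nonnegative. By Riemann--Roch, each has Euler characteristic at least
\[
p^2\bigl(\tfrac12(aC+mN+\varepsilon H)^2-J^2\Lambda\bigr)+O(p).
\]
By \eqref{numbers}, $\frac12(aC+mN+\varepsilon H)^2\ge ac-(a+J)^2\Lambda$.
\end{proof}

Let $o\notin C$ be a regular point of $\G$, and let $u$ be a first integral at $o$ with $du\neq0$. Let $\E(o,u,n)\subset\E$ be the subsheaf of those $P$ for which $P(u)$, restricted to the leaf through $o$, vanishes to order at least $n$ at $o$.

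\begin{lemma}\label{zero}
Assume $(*)$ and \eqref{constants}, and put $n=2c(a+4)^2w^2$. For $o$ in a dense Zariski open subset of $S$ and for every $u$, we have $h_p(\E(o,u,n))=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the generic jet.} Regard $\KK=\K_r$ as a field of parameters, and let $\partial=1\otimes v$ be the derivation of the parameters. The surface $S_\KK$ has a tautological point $o$, with completed local ring $\widehat\OO$, and there is a tautological jet at $o$. Evaluation along the leaf through $o$ is given by
\[
\ev(P\otimes\lambda)=\lambda\sum_{i\ge0}v^i(P)\frac{z^i}{i!}\in\KK[[z]],\qquad P\in\W_\K,\quad\lambda\in\KK .
\]
It identifies $\KK[[z]]$ with $\widehat\OO/(\zeta)$, where $\zeta$ is an equation of the leaf, and it satisfies
\[
\ev\circ\,\partial=(v-\partial_z)\circ\ev .
\]
So $\partial$ preserves the ideal $(\zeta)$. Moreover, any $\widehat\OO$-linear lift of $\ev$ to a map $\E\otimes\widehat\OO\to\widehat\OO$ commutes with $\partial$ modulo $\zeta$.

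Let $\pi:\widetilde S\to S_\KK$ be the blow-up of $o$ and of the next $n-1$ infinitely near points of the leaf. Let $E_1,\dots,E_n$ be the total transforms of the exceptional curves, and put $E=\sum E_i$. Note that $E_1$ is the reduced exceptional divisor, and that $(\zeta,z^n)$ generates $\OO(-E)$.

The valuation $\nu_i$ of the $i$-th exceptional curve is monomial, with $\nu_i(z)=1$ and $\nu_i(\zeta)=i$. Hence $\partial$ lowers each $\nu_i$ by at most one. It follows that
\[
\widetilde\E=\ker(\ev:\pi^*\E\to\OO_E)\qquad\text{satisfies}\qquad\partial\widetilde\E\subset\widetilde\E(E_1).
\]

\emph{Step 2: a nef class.} The class $D=C+\varepsilon H$ is nef and $D^2\ge c$, by \eqref{numbers} and \eqref{constants}. Put $\ell=(a+4)w$ and $\theta=1/(2\ell)$, so that $\theta^2=c/(2n)$ and $n\theta=c\ell$. We claim that $\widetilde D=\pi^*D-\theta E$ is nef.

It is nonnegative on the exceptional curves. So it suffices to show that $D\cdot\Gamma\ge\theta\nu$ for every irreducible curve $\Gamma=\{\gamma=0\}\subset S_\KK$ with $\nu=\nu_n(\gamma)\ge1$. Here $\gamma$ is a section of a line bundle defined over $\C$.

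If $\partial\gamma$ were a multiple of $\gamma$, we could rescale $\gamma$ to have coefficients in $L_r$. Then $(*)$ would give $\gamma(o)\neq0$. So $\gamma$ and $\partial\gamma$ have no common component.

Their multiplicities at the $n$ centers form two nonincreasing sequences, with sums $\nu$ and at least $\nu-1$. Noether's formula and Chebyshev's sum inequality give $\Gamma^2\ge\nu(\nu-1)/n$. If $\nu\ge2$, the Hodge index theorem yields
\[
(D\cdot\Gamma)^2\ge c\nu^2/(2n)=\theta^2\nu^2 .
\]
If $\nu=1$ and $C\cdot\Gamma\ge1$, then $D\cdot\Gamma\ge1$. If $\nu=1$ and $C\cdot\Gamma=0$, then some member of the pencil spanned by $\gamma$ and $\partial\gamma$ contains $C$. In that case $H\cdot\Gamma\ge\delta$ and $D\cdot\Gamma\ge c$. The claim follows.

\emph{Step 3: slopes.} Let $\Theta$ be an ample $\Q$-divisor on $\widetilde S$, and consider the Harder--Narasimhan filtration of $\widetilde\E$ with respect to $\Theta$. Let $V$ be the first term after which the slope drops by more than $E_1\cdot\Theta$. If there is no such drop, take $V=\widetilde\E$. The $\OO$-linear map $V\to(\widetilde\E/V)(E_1)$ induced by $\partial$ is zero, for slope reasons.

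So the generic fiber of $V$ is stable under $\partial$, and its reduced echelon basis is killed by $\partial$. Clearing denominators, we find in it a nonzero element of $\W_\K\otimes L_r$. By $(*)$, the evaluation of this element does not vanish at $o$. Hence the saturation $\overline V$ of $V$ in $\pi^*\E$ maps onto $\OO_E$, and $c_1(V)=c_1(\overline V)-E$.

We bound the slope of $\overline V$ by Lemma \ref{filtration}, and obtain
\[
\mu_{\max}(\widetilde\E)+\varepsilon H\cdot\Theta\ \le\ \max_{0\le m\le J}(aC+mN+\varepsilon H)\cdot\Theta-\frac{E\cdot\Theta}{w}+w\,E_1\cdot\Theta .
\]
By \eqref{numbers} and \eqref{constants}, the value of the right hand side at $\Theta=\widetilde D$ is at most
\[
(a+3)c-\frac{c\ell}{w}+w\theta=-c+\frac1{2(a+4)}<0 .
\]
So $\mu_{\max}(\widetilde\E)+\varepsilon H\cdot\Theta<0$ for some ample $\Theta$ close to $\widetilde D$.

\emph{Step 4: specialization.} This inequality and the ampleness of $\Theta$ are open conditions, so they hold for a general complex jet. The group $G_r$ acts by automorphisms on $\E$, and transitively on the nondegenerate jets at a given point. Hence they hold for every $u$ at every point $o$ of a dense open set.

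Fix such a pair $(o,u)$. By the Mehta--Ramanathan theorem, the $\Q$-twisted bundle $\widetilde\E^*\langle-\varepsilon H\rangle$ is ample on a general curve in a large multiple of $\Theta$. Ampleness is open, so this remains true on a general such curve modulo $p$. It is also preserved by Frobenius pull-back. Thus $\Fr^*\widetilde\E\otimes\OO(\lfloor\varepsilon p\rfloor H)$ has no sections on the general member of a covering family of curves. So it has no sections at all. Since $\pi^*\E(o,u,n)$ maps to $\widetilde\E$, and this map is generically an isomorphism, the lemma follows.
\end{proof}

\section{Bounds for the degree of an invariant curve}

\begin{proposition}\label{key}
Let $A\ge1$ and $J\ge r\ge0$ be integers, and let $w$ be the rank of $\W_{r,J}$. Assume that $(*)$ holds, and let $C$ be an irreducible invariant curve with
\[
e_C(J+8A+4)\le Aw .
\]
Then $\deg C\le c(A,J)\,\Lambda\,d$, where $c(A,J)$ is a computable function of $A$ and $J$ alone.
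\end{proposition}

\begin{proof}
With $c_0$ as in Lemma \ref{levels}, put
\[
a=4A+1,\qquad k=8A+4,\qquad c=\bigl(c_0+1+2(a+J)^2\bigr)\Lambda,\qquad n=2c(a+4)^2w^2 .
\]
We will show that $\delta=\deg C\le nd+2J(d+1)$. Suppose not. Then \eqref{constants} holds.

Let $T$ be a general line, with an affine coordinate $t$ whose pole is a general point of $T$. The line avoids the singular points, meets $C$ transversely in $\delta$ points, and has $d$ tangencies with $\G$. At a finite point $o\in T$ which is not a tangency, let $u_o$ be the local first integral whose restriction to $T$ is $t$.

\emph{The auxiliary sheaf.} Put $b=k\delta/2$. Let $\mathcal K\subset\E[t]$ be the sheaf of polynomials of degree at most $b$ in $t$ which lie in $\E^k_{u_o}$ for all $o\in T\cap C$.

Lemma \ref{count}(3) gives $h_p(\E)\ge4Awcp^2+O(p)$. Lemmas \ref{levels} and \ref{count}(1) give $h_p(\E[t]/\E^k_{u_o})\le2kAwcp^2+O(p)$. Therefore
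\begin{equation}\label{positive}
h_p(\mathcal K)\ \ge\ \bigl(4(b+1)-2k\delta\bigr)Awcp^2+O(p)\ =\ 4Awcp^2+O(p).
\end{equation}
We now show that $h_p(\mathcal K)=0$, which is a contradiction for large $p$.

\emph{Restriction to the leaves through $T$.} Let $T_n\subset S\times T$ be the subscheme whose fiber over $o\in T$ is the truncation of length $n$ of the leaf through $o$. Let $p_1$ and $p_2$ be its two projections. Then $\OO_{T_n}$ is filtered by the line bundles $K_\G^{i}|_T$, with $0\le i<n$.

Evaluating on $u_o$ at the point $o$ gives a map $\W|_T\to\OO_T(\Delta)$, for a divisor $\Delta$ of degree at most $2J(d+1)$. To see this, let $s$ be a transverse coordinate. At a tangency of order $\tau$, the first integral is a function of $s^{1/(\tau+1)}$. So its $i$-th derivative has a pole of order at most $(\tau+1)i-1\le2\tau i$ on $T$. At $t=\infty$ the order of the pole is at most $i+1\le2i$.

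Parallel transport along the leaves extends this map to $p_1^*\W\to p_2^*\OO_T(\Delta)$ on $T_n$. Since $C$ is invariant, $p_1^*C=p_2^*(C|_T)$ on $T_n$. So polynomials of degree at most $b$ in $\E[t]$ restrict to sections of $p_2^*\OO_T(\Delta+b\infty+aC|_T)$.

Near $o\in T\cap C$, the map $p_1$ identifies $T_n$ with a thickening of $T$ in $S$, and $p_2$ becomes $u_o$. There the restriction of $P$ is $P(u_o)$. By the definition of $\mathcal K$, we obtain an $\OO_S$-linear map
\[
\mathcal K\longrightarrow\mathcal R=p_{1*}p_2^*\OO_T\bigl(\Delta+b\infty+(a-k)C|_T\bigr).
\]
We have $b+(a-k)\delta=-\delta$. So $\mathcal R$ is filtered by line bundles on $T$ of degree at most
\[
-\delta+2J(d+1)+(n-1)(d-1)\le-2 .
\]
By Lemma \ref{count}(2), $h_p(\mathcal R)=0$.

\emph{The kernel.} Let $\mathcal K'$ be the kernel of $\mathcal K\to\mathcal R$, and choose general points $o_0,\dots,o_b$ of $T$. Substituting the values $t(o_i)$ for $t$ embeds $\mathcal K'$ in $\bigoplus_i\E(o_i,u_{o_i},n)$. By Lemma \ref{zero}, $h_p(\mathcal K')=0$. Hence $h_p(\mathcal K)=0$, contradicting \eqref{positive}.
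\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{linear}]
By Lemma \ref{order} and the remarks following it, the order of $\F$ is $3$ or $\infty$.

Suppose that the order is infinite. Since $M(J)=e^{O(\sqrt J)}$, there is a $J$ with $M(J+20)\le2M(J)$. Apply Proposition \ref{key} with this $J$, with $r=J$ and with $A=2$.

Suppose that the order is $3$. Take $r=2$, $J=400$ and $A=5$. Then $w=201^2$, and Lemma \ref{rank} gives $e_C(444)\le445^2\le5w$. So Proposition \ref{key} applies again.
\end{proof}

\section{Foliations with a Liouvillian first integral}

The last proof establishes Theorem \ref{main} for foliations of order $3$ or $\infty$. In this section we treat orders $1$ and $2$. A quantity is called \emph{bounded} if its absolute value is at most a computable function of $d$ and $\Lambda$.

At most $2\Lambda$ irreducible invariant curves pass through singular points of $\G$, and their intersection numbers are bounded. Any other invariant curve has intersection number zero with every invariant curve. By a \emph{cluster} we mean a connected component of the union of all the invariant curves of $\G$.

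\begin{proof}[\bf Proof of Theorem \ref{main} in order $1$]
Here $\Omega^\eta$ is a rational differential and the residues are rational numbers. Let $C$ be an invariant curve with $\rho=\rho(C)<1$. Its holonomy preserves $\Omega^\eta$, so it is finite.

Suppose that $C=\{x=0\}$ meets an invariant curve $C'=\{y=0\}$ with residue $\rho'$. Let $\lambda$ and $\lambda'$ be the eigenvalues, at the intersection point, in the directions transverse to $C$ and to $C'$. Near this point $\Omega$ is $x^{-\rho}y^{-\rho'}$ times a generator of $N^*$. As $\Omega$ is closed,
\[
(1-\rho)\lambda+(1-\rho')\lambda'=0 .
\]
The eigenvalues are not both zero, so $\lambda'\neq0$. Also $\lambda\neq0$, because the strong separatrix of a saddle-node has infinite holonomy. Since $\lambda/\lambda'$ is not a positive rational number, we get $\rho'<1$.

Thus all the components $C_i$ of the cluster containing $C$ have residues $\rho_i<1$. Put $R=\sum(1-\rho_i)C_i$. By \eqref{residues},
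\[
R\cdot C_j=\#\{\text{nodes of the cluster on }C_j\}-\sum_qZ_q(C_j)\le0 .
\]

Suppose that equality holds for every $j$. Then every singular point on the cluster is one of its nodes. Near each point of the cluster, termwise integration gives a primitive of $\Omega$ of the form $x^{1-\rho_i}$ or $x^{1-\rho_i}y^{1-\rho_j}$, times a unit. The $\eta$-th powers of these primitives glue to a holomorphic first integral whose zero set is the cluster. The nearby levels are compact, which contradicts Jouanolou's theorem.

Hence the cluster is negative definite. The equations $\sum\rho_iC_i\cdot C_j=N\cdot C_j$ and Cramer's rule then show that the $\rho_i$ are bounded.

If $\eta>60$, apply Proposition \ref{key} with $r=1$, $J=60$ and $A=3$. This is allowed, since $(*)$ holds and $e_C(88)\le89$ by Lemma \ref{rank}(3). If $\eta\le60$, apply it with $r=J=0$ and $A=\lceil60(1-\rho)\rceil$.

So the invariant curves with residue less than $1$ have bounded degree and bounded residue. Intersecting \eqref{residues} with $H$ now bounds the sum of the degrees of the curves with residue at least $1$.
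\end{proof}

In order $2$ we use a theorem of Cousin and Pereira \cite[Theorem A]{CP}. It states that a transversely affine foliation on a projective manifold either is defined by a closed rational $1$-form after a generically finite Galois cover, or is the pull-back, under a rational map, of a transversely affine Riccati foliation on a surface.

\begin{lemma}\label{negative}
Suppose that $\F$ has order $2$. Let $R$ be an effective divisor whose support is a cluster, with $R\cdot C=0$ for every component $C$ of $R$. Then some component of $R$ has a residue with nonnegative real part.
\end{lemma}

\begin{proof}
The first alternative in the theorem of Cousin and Pereira would produce a nonconstant element of $L_1$. So the second one holds. There are then a rational map $g$ from $S$ to a curve, rational $1$-forms $\beta_0,\beta_1$ on that curve, and $Y\in\K$, such that $\G$ is defined by
\[
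dY-Yg^*\beta_1-g^*\beta_0 .
\]
The function $Y$ is not constant along the fibers of $g$. Two distinct affine structures would again force order $1$. So we may compute residues with this form in place of $\omega$ and with $\beta=g^*\beta_1$.

Blow up until $g$ is a morphism. Since $\G$ is reduced, all the new curves are invariant. Call a curve \emph{horizontal} if $g$ is nonconstant on it. The horizontal poles of $Y$ exist, are invariant, and have residue at least $2$.

There is no other horizontal invariant curve. Indeed, such a curve would give an algebraic solution of the affine equation. Taking the trace gives a rational solution $Y_0$. Dividing the defining form by $Y-Y_0$ gives a closed form, so the order would be $1$.

Now assume that all the residues on $R$ have negative real part. The residue of the exceptional curve of a blow-up is the sum of the residues of the branches through the center, minus a nonnegative integer. So the same is true on the pull-back $R'$ of $R$. Hence $R'$ has no horizontal component.

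As $R'$ is connected and $R'^2=0$, its support is a whole fiber of the Stein factorization of $g$. This fiber meets a horizontal invariant curve. But the support of $R'$ is a connected component of the union of the invariant curves, a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main} in order $2$]
Call an invariant curve \emph{special} if its residue lies in $\{2,\dots,89\}$, and \emph{ordinary} otherwise. If $C$ is ordinary, then $e_C(88)\le177$ by Lemma \ref{rank}(2). So Proposition \ref{key}, with $r=1$, $J=60$ and $A=3$, bounds its degree.

Taking real parts in \eqref{residues}, write $N\equiv R_{\rm sp}+R_{\rm ord}$, where the two divisors are supported on the special and on the ordinary curves. It suffices to bound $R_{\rm sp}\cdot H$ from above, that is, to bound $R_{\rm ord}\cdot H$ from below.

The intersection numbers of $R_{\rm ord}=N-R_{\rm sp}$ with the invariant curves are bounded. By Cramer's rule we can write $R_{\rm ord}=R_0+R_1$, with both terms supported on ordinary curves, in such a way that:
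\begin{itemize}
\item the coefficients of $R_0$ are at most a bounded number $\Lambda'$ in absolute value;
\item $R_1$ is orthogonal to every invariant curve.
\end{itemize}
The number $R_0\cdot H$ is bounded. So we are done if $R_1$ is numerically trivial.

Otherwise $R_1$ is a nonzero isotropic class. By the Hodge index theorem, the intersection form on the invariant curves is then negative semidefinite. By Zariski's lemma, $R_1=\sum t_jD_j$ with $t_j\neq0$. Here the $D_j$ are primitive effective divisors whose supports are distinct clusters, and each $D_j$ is orthogonal to its own components.

These clusters consist of ordinary curves, and the coefficients of the $D_j$ are bounded by Cramer's rule. By Jouanolou's theorem, $\sum D_j\cdot H$ is therefore bounded. Finally, $t_j\ge-\Lambda'$. If not, all the residues on $D_j$ would have negative real part, contradicting Lemma \ref{negative}. Hence $R_1\cdot H$ is bounded from below, and the proof is complete.
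\end{proof}

\section{Some Examples}

\begin{example}
The exponents must appear in Theorem \ref{main}. For a positive integer $m$, the vector field
\[
\frac{\partial}{\partial x}+(2xy-y^2-2m)\frac{\partial}{\partial y}
\]
defines a foliation of degree $2$. It is the Riccati equation attached to Hermite's equation. If $H_m$ is the $m$-th Hermite polynomial, the irreducible curve $yH_m(x)=H_m'(x)$ is invariant and has degree $m+1$. There is no rational first integral, because the Wronskian $e^{x^2}$ of Hermite's equation is transcendental. Here $\Lambda$ is forced to tend to infinity with $m$.
\end{example}

\begin{example}
Foliations with a rational first integral must be excluded. Lins Neto \cite{LN} studied the foliations of degree $4$ given by
\[
(x^3-1)(x-\alpha y^2)\frac{\partial}{\partial x}+(y^3-1)(y-\alpha x^2)\frac{\partial}{\partial y}.
\]
Outside a finite set of parameters their singularities have constant analytic type, so $\Lambda$ is constant. For a countable dense set of parameters they have rational first integrals, of unbounded degree.

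Theorem \ref{main} shows that every example of this kind arises in the same way. In any family of foliations with bounded degree and bounded exponents, a member having an irreducible invariant curve of sufficiently large degree has a rational first integral.
\end{example}

The foliations in both examples are transversely projective. We do not know whether, for foliations which are not transversely projective, the exponents can be removed from the bound altogether.

\begin{thebibliography}{99}

\bibitem{BM} {\sc F. Bogomolov and M. McQuillan}, {\it Rational curves on foliated varieties}, in Foliation Theory in Algebraic Geometry, Springer, 2016, 21--51.

\bibitem{Bo} {\sc J.-B. Bost}, {\it Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES {\bf 93} (2001), 161--221.

\bibitem{Br} {\sc M. Brunella}, {\it Birational Geometry of Foliations}, IMPA Monographs 1, Springer, 2015.

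\bibitem{CaC} {\sc A. Campillo and M. Carnicer}, {\it Proximity inequalities and bounds for the degree of invariant curves by foliations of $\mathbb P^2_{\C}$}, Trans. Amer. Math. Soc. {\bf 349} (1997), 2211--2228.

\bibitem{Ca} {\sc M. Carnicer}, {\it The Poincar\'e problem in the nondicritical case}, Ann. of Math. {\bf 140} (1994), 289--294.

\bibitem{Cs} {\sc G. Casale}, {\it Feuilletages singuliers de codimension un, groupo\"ide de Galois et int\'egrales premi\`eres}, Ann. Inst. Fourier {\bf 56} (2006), 735--779.

\bibitem{CL} {\sc D. Cerveau and A. Lins Neto}, {\it Holomorphic foliations in $\C\mathrm P(2)$ having an invariant algebraic curve}, Ann. Inst. Fourier {\bf 41} (1991), 883--903.

\bibitem{CC} {\sc G. Ch\`eze and T. Combot}, {\it Symbolic computations of first integrals for polynomial vector fields}, Found. Comput. Math. {\bf 20} (2020), 681--752.

\bibitem{CLP} {\sc G. Cousin, A. Lins Neto and J. V. Pereira}, {\it Toward effective Liouvillian integration}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 55} (2022), 185--223.

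\bibitem{CP} {\sc G. Cousin and J. V. Pereira}, {\it Transversely affine foliations on projective manifolds}, Math. Res. Lett. {\bf 21} (2014), 985--1014.

\bibitem{EL} {\sc L. Ein and R. Lazarsfeld}, {\it Seshadri constants on smooth surfaces}, Ast\'erisque {\bf 218} (1993), 177--186.

\bibitem{GM} {\sc C. Galindo and F. Monserrat}, {\it The Poincar\'e problem, algebraic integrability and dicritical divisors}, J. Differential Equations {\bf 256} (2014), 3614--3633.

\bibitem{Gi} {\sc D. Gieseker}, {\it On a theorem of Bogomolov on Chern classes of stable bundles}, Amer. J. Math. {\bf 101} (1979), 77--85.

\bibitem{Jo} {\sc J.-P. Jouanolou}, {\it \'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. 708, Springer, 1979.

\bibitem{LN} {\sc A. Lins Neto}, {\it Some examples for the Poincar\'e and Painlev\'e problems}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 35} (2002), 231--266.

\bibitem{Pe} {\sc J. V. Pereira}, {\it On the Poincar\'e problem for foliations of general type}, Math. Ann. {\bf 323} (2002), 217--226.

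\bibitem{PS} {\sc J. V. Pereira and R. Svaldi}, {\it Effective algebraic integration in bounded genus}, Algebr. Geom. {\bf 6} (2019), 454--485.

\bibitem{Po} {\sc H. Poincar\'e}, {\it Sur l'int\'egration alg\'ebrique des \'equations diff\'erentielles du premier ordre et du premier degr\'e}, Rend. Circ. Mat. Palermo {\bf 5} (1891), 161--191.

\bibitem{PrS} {\sc M. J. Prelle and M. F. Singer}, {\it Elementary first integrals of differential equations}, Trans. Amer. Math. Soc. {\bf 279} (1983), 215--229.

\bibitem{Si} {\sc M. F. Singer}, {\it Liouvillian first integrals of differential equations}, Trans. Amer. Math. Soc. {\bf 333} (1992), 673--688.

\bibitem{SS} {\sc C. Spicer and R. Svaldi}, {\it Effective generation for foliated surfaces: results and applications}, J. Reine Angew. Math. {\bf 795} (2023), 45--84.

\bibitem{Va} {\sc S. Vassiliadis}, {\it Explicit bounds on foliated surfaces and the Poincar\'e problem}, arXiv:2511.08388.

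\end{thebibliography}

\end{document}
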